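\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sM}{\mathsf M}
\newcommand{\bi}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\HRic}{\operatorname{HRic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Undecidability of the cscK problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

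\begin{document}

\begin{abstract}
We prove that no algorithm can decide whether a polarized manifold admits a constant scalar curvature K\"ahler metric. This holds already for the K-semistable polarizations of one fixed smooth toric variety. It follows that uniform K-stability and the convergence of the Ricci iteration are undecidable, and that the stability margin of a class containing such a metric has no computable lower bound. The proof encodes products of matrices in Donaldson's functional on convex functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central question of K\"ahler geometry asks which K\"ahler classes carry a canonical metric. Given a compact K\"ahler manifold $(X,\omega)$ of dimension $n$, one looks for $\omega^*\in\{\omega\}$ with
$$
\tr_{\omega^*}\Ric(\omega^*)=\bar R,
$$
where $\bar R$ is a constant. Such a metric is called a constant scalar curvature K\"ahler (cscK) metric.

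Several exact criteria are now known. Existence is equivalent to properness of the K-energy modulo automorphisms \cite{BDL,CC1,CC2}. For polarized manifolds it is also equivalent to strengthened forms of K-stability, such as uniform K-stability relative to the automorphism group \cite{BJ,DZ,Tru}. Liu \cite{Liu} has announced that K-polystability in the original sense is not enough. Each of these criteria quantifies over infinitely many potentials or degenerations.

There is also a procedure for finding the metric. For a step size $\tau>0$, Rubinstein's \emph{Ricci iteration} \cite{Rub} is
\begin{equation}\label{eq:ite}
\frac{\omega_{i+1}-\omega_i}{\tau}=-\Ric(\omega_{i+1})+\HRic(\omega_{i+1}),
\end{equation}
where $\HRic$ is the harmonic part of the Ricci form. Zhang \cite[Theorem 1.6]{Zh} proved that if the class contains a cscK metric, then this sequence exists and converges to one modulo automorphisms. The procedure does not say when to give up, and so one is led to the following.

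\begin{problem}\label{prob}
Is there an algorithm that decides whether a given polarized manifold admits a cscK metric?
\end{problem}

Tian and Zhang \cite[\S1]{TZ} recently singled out the search for a computable stability criterion as an urgent problem. Our main result answers Problem \ref{prob} in the negative, even when the manifold is fixed.

\begin{theorem}\label{thm:main}
There is a smooth projective toric variety $X$, of dimension $3368$, with the following property. No algorithm can decide, given an ample line bundle $L$ on $X$, whether $c_1(L)$ contains a cscK metric.
\end{theorem}

The input here is the integer vector representing $L$ in a basis of the Picard group. Since proofs can be enumerated, the theorem has a logical consequence. If ZFC proves no false statement about the existence of these metrics, then for some $L$ it proves neither existence nor nonexistence.

We deduce Theorem \ref{thm:main} from a reduction. An \emph{instance} of size $d$ is a triple $\sM=(M_1,M_2,\xi)$ of two $d\times d$ matrices and a vector, all with nonnegative rational entries. For a word $\bi=(i_1,\dots,i_k)$ in $\{1,2\}$, possibly empty, put $M_\bi=M_{i_1}\cdots M_{i_k}$. We say that $\sM$ \emph{overflows} if some entry of $\xi^TM_\bi$ exceeds $1$ for some $\bi$. This property is undecidable for $d=47$ (see \S\ref{sec:matrix}).

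\begin{theorem}\label{thm:reduction}
For each $d\ge1$ there are a smooth projective toric variety $X$ of dimension $68d+172$ and an algorithm that assigns to each instance $\sM$ of size $d$ an ample line bundle $L_\sM$ on $X$, such that:
\begin{enumerate}
\item the Donaldson functional of $(X,L_\sM)$ is nonnegative on convex functions;
\item $c_1(L_\sM)$ contains a cscK metric if and only if $\sM$ overflows.
\end{enumerate}
\end{theorem}

By (1) the Futaki invariant vanishes, so the existence of extremal metrics is undecidable too. So is every stability condition that is equivalent to the existence of a cscK metric. For the Ricci iteration we obtain the following, with $X$ the variety for $d=47$.

\begin{corollary}\label{cor:ite}
Each $(X,L_\sM)$ is K-semistable, and the Ricci iteration exists in $c_1(L_\sM)$ for every step size and every initial metric. No algorithm can decide from $L_\sM$ whether it converges to a cscK metric modulo automorphisms.
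\end{corollary}

The constants in the existence theory cannot be made effective either. Let $\mathfrak m(L)$ be the best constant in the uniform stability inequality, defined in \eqref{eq:margin} below.

\begin{corollary}\label{cor:margin}
For every computable function $\varphi$ from ample line bundles on $X$ to $\QQ_{>0}$, there is an $L$ such that $c_1(L)$ contains a cscK metric and $0<\mathfrak m(L)<\varphi(L)$.
\end{corollary}

We know of no earlier undecidability result for canonical K\"ahler metrics. The noncomputability phenomena for Einstein metrics in \cite{Nab} come from the impossibility of recognizing a manifold, whereas our manifold is fixed and simply connected. We make no attempt to minimize the dimension. Our argument does not settle whether K-semistability, or K-polystability in the original sense, is decidable.

The closest earlier construction is the K-semistable toric surface of Tian--Zhang \cite[\S4]{TZ}, whose Donaldson functional vanishes on a smooth non-affine convex function. We need a polygon of this kind with more precise properties, and we build one directly. The possibility of such collapsing strips goes back to Donaldson \cite{Don}. Writing his functional as the double divergence of a nonnegative matrix field is also an idea from \cite{Don}; see further \cite[Chapter 4]{Sz}. Fibrations are used to produce polynomial weights in \cite{ACGT,Liu}. The convex function that we attach to a set of matrices is the extremal seminorm of Rota--Strang \cite{RS}; compare \cite{BT}.

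The proof has three steps. We first translate an instance into linear conditions on the Hessian of a convex function. We then express these conditions through one measure with polynomial density on a product of polygons. Finally we realize this measure \emph{exactly} as the push-forward of the Donaldson functional of a rational Delzant polytope, and show that the additional variables create no instability.

\medskip
\textbf{Organization.} Section \ref{sec:functional} contains the toric preliminaries. The first step is carried out in \S\ref{sec:matrix}, the second in \S\ref{sec:polygons} and \S\ref{sec:densities}, and the third in \S\ref{sec:construction} and \S\ref{sec:estimate}, where the two theorems are proved. The corollaries are proved in \S\ref{sec:consequences}.

\section{The Donaldson functional}\label{sec:functional}

Let $\Pi=\bigcap_F\{l_F\ge0\}\subset\RR^n$ be a Delzant polytope, where the affine functions $l_F$ have primitive integral linear parts. If its vertices are rational, we call $\Pi$ rational. It then determines a smooth projective toric variety with an ample $\QQ$-line bundle. Let $d\zeta$ be Lebesgue measure, and let $d\sigma$ be the measure on $\partial\Pi$ with $d\sigma\wedge dl_F=\pm d\zeta$ along $F$. Their total masses are written $|\Pi|$ and $|\partial\Pi|$. The Donaldson functional is
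$$
\cL_\Pi(f)=\int_{\partial\Pi}f\,d\sigma-\frac{|\partial\Pi|}{|\Pi|}\int_\Pi f\,d\zeta .
$$

Let $\cC(\Pi)$ be the set of convex functions on the interior whose boundary values, taken as limits along rays from an interior point $o$, are integrable. If $f\ge f(o)=0$, the \emph{dilates} $f(o+t(\cdot-o))$ are continuous on $\Pi$ and increase to $f$ as $t\uparrow1$. We use this to pass from continuous functions to $\cC(\Pi)$.

We call $\Pi$ \emph{stable} if $\cL_\Pi\ge0$ on $\cC(\Pi)$, with equality only for affine functions. With $o$ the barycenter, put
\begin{equation}\label{eq:margin}
\mathfrak m(\Pi)=\inf\Big\{\cL_\Pi(f)\ \Big|\ f\in\cC(\Pi),\ f\ge f(o)=0,\ \int_{\partial\Pi}f\,d\sigma=1\Big\}.
\end{equation}

\begin{theorem}[{\cite[\S5.2]{Don}, \cite{CLS}, \cite[Theorem 1.8]{CC2}; see also \cite[Theorem 1.12]{Li}}]\label{thm:toric}
For a rational Delzant polytope $\Pi$ the following are equivalent:
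\begin{enumerate}
\item the corresponding K\"ahler class contains a cscK metric;
\item $\Pi$ is stable;
\item $\cL_\Pi$ vanishes on affine functions and $\mathfrak m(\Pi)>0$.
\end{enumerate}
\end{theorem}

In particular, a product of stable rational polytopes is stable.

A convex function $f$ is \emph{flat along $v$} on a connected open set if $\partial_v^2f=0$ there. Its Hessian is a nonnegative matrix of measures, so this is the same as saying that $\partial_vf$ is constant there.

Let $\mu$ be a signed measure on $\Pi$ with $|\mu|\le C(d\sigma+d\zeta)$. A \emph{certificate} for $\mu$ is an identity of distributions on $\RR^n$,
$$
\mu=\sum_v\partial_v^2m_v .
$$
Here $v$ runs over a finite list of constant vectors, and each $m_v$ is a bounded nonnegative function that vanishes outside $\Pi$ and has $\partial_vm_v\in L^\infty(\RR^n)$.

\begin{lemma}\label{lem:cert}
If $\mu$ has a certificate, then $\mu(f)\ge0$ for $f\in\cC(\Pi)$. If $\mu(f)=0$, then $\partial_v^2f=0$ on any open set on which $m_v$ has locally a positive lower bound.
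\end{lemma}

\begin{proof}
Let $0\le\chi\le m_v$ be continuous, with compact support in the interior. If $f$ is smooth and convex near $\Pi$, then
$$
\mu(f)=\sum_{v'}\int m_{v'}\partial_{v'}^2f\ge\int\chi\,\partial_v^2f .
$$
In general, apply this to mollifications of the dilates of $f$ and pass to the limit.
\end{proof}

The next lemma shows that stability survives small symmetric cuts.

\begin{lemma}\label{lem:cuts}
Let $R^*=-R^*$ be stable, and fix a finite set of primitive vectors containing its normals. There are $c,C>0$ with the following property. If $R=-R$ is a Delzant polytope with normals in this set, sufficiently close to $R^*$ in the Hausdorff distance, then every even $f\in\cC(R)$ satisfies
\begin{align}
\int_{R\setminus tR}(f-f(0))&\le C(1-t)\int_{\partial R}(f-f(0))\,d\sigma,\qquad 0\le t<1,\label{eq:shell}\\
\cL_R(f)&\ge c\int_{\partial R}(f-f(0))\,d\sigma.\label{eq:slack}
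\end{align}
In particular $R$ is stable.
\end{lemma}

\begin{proof}
An even convex function is minimal at $0$, and we may assume $f(0)=0$. On the cone over a facet $F$, the volume element at the point $ru$, $u\in F$, is $l_F(0)r^{n-1}dr\,d\sigma$. The numbers $l_F(0)$ are bounded and $f(ru)\le f(u)$. This gives \eqref{eq:shell}.

If \eqref{eq:slack} fails, there are $R_k\to R^*$ and even $f_k$ with $f_k(0)=0$, $\int_{\partial R_k}f_k\,d\sigma=1$ and $\limsup\cL_{R_k}(f_k)\le0$. By \eqref{eq:shell}, a subsequence converges locally uniformly to an even convex function $f$, and $\int_{R_k}f_k\to\int_{R^*}f$. The boundary measures converge weakly, so for $r<1$
$$
\int_{\partial R^*}f(ru)\,d\sigma=\lim_k\int_{\partial R_k}f_k(ru)\,d\sigma\le1 .
$$
Therefore
$$
\int_{\partial R^*}f\,d\sigma\le1\le\frac{|\partial R^*|}{|R^*|}\int_{R^*}f .
$$
So $f$ is even and nonzero, hence not affine, and $\cL_{R^*}(f)\le0$. This is a contradiction.

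Finally, $\cL_R$ depends only on the even part of $f$, and a convex function with affine even part is affine. Thus $R$ is stable.
\end{proof}

\section{Matrix products and convex functions}\label{sec:matrix}

Our source of undecidability is the strict threshold problem for probabilistic automata.

\begin{theorem}[Blondel--Canterini \cite{BC}]\label{thm:BC}
No algorithm can decide the following problem. The input consists of two rational column-stochastic $46\times46$ matrices $Z_1,Z_2$, a rational probability vector $\mathbf p$, a rational vector $\mathbf f\in[0,1]^{46}$, and a rational $\vartheta>0$. The question is whether $\mathbf f^TZ_\bi\mathbf p>\vartheta$ for some nonempty word $\bi$.
\end{theorem}

Given such data, put
$$
M_i=\begin{pmatrix}0&0\\ \vartheta^{-1}Z_i\mathbf p&Z_i\end{pmatrix},\qquad \xi=\begin{pmatrix}0\\ \mathbf f\end{pmatrix}.
$$
For a nonempty word, the first entry of $\xi^TM_\bi$ is $\vartheta^{-1}\mathbf f^TZ_\bi\mathbf p$. The other entries, and all entries of $\xi$, are at most $1$. So overflow is undecidable for $d=47$.

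From now on fix $d$ and put $N=2d+5$. Let $h>0$. A \emph{constraint} is a pair $(B,v)$, where $B$ is a product of $N$ open intervals with endpoints in $\{-h,0,1,1+h\}$ and $v\in\QQ^N\cap[-1,1]^N$. A \emph{solution} of a list of constraints is a convex function $g$ on $(-h,1+h)^N$ such that:
\begin{itemize}
\item for each $j$, $g$ is flat along $e_j$ on $\{x_j<0\}$ and on $\{x_j>1\}$;
\item for each constraint $(B,v)$, $g$ is flat along $v$ on $B$.
\end{itemize}

\begin{proposition}\label{prop:compiler}
From an instance $\sM$ one can compute a list of constraints, of length depending only on $d$, with the following property. If $\sM$ overflows, every solution is affine. Otherwise there is a non-affine Lipschitz solution.
\end{proposition}

\begin{proof}
Suppose $g$ satisfies the first condition above. After subtracting an affine function we have $g(0)=0$ and
\begin{equation}\label{eq:clamp}
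0\le\partial_jg\le\lambda_j,\qquad g(x)=g(\bar x)+\sum_j\lambda_j(x_j-1)_+ ,
\end{equation}
where $\lambda_j\ge0$ are constants and $\bar x$ is the point of $[0,1]^N$ nearest to $x$. The function $g$ is affine if and only if all $\lambda_j$ vanish. Conversely, let $g$ be continuous and convex on $[0,1]^N$ with $0\le\partial_jg\le\lambda_j$. Its extension \eqref{eq:clamp} is convex, because it equals
$$
\inf_{x'\in[0,1]^N}\Big(g(x')+\sum_j\lambda_j(x_j-x'_j)_+\Big).
$$

To a face $\Gamma$ of the cube we associate a box. Its $j$-th factor is $(-h,0)$ if $x_j=0$ on $\Gamma$, it is $(1,1+h)$ if $x_j=1$ on $\Gamma$, and it is $(0,1)$ otherwise. For $v$ tangent to $\Gamma$, flatness along $v$ on this box says that $\partial_v(g|_\Gamma)$ is constant. Now take $v=e_j$ tangent to $\Gamma$. If we enlarge the $j$-th factor to $(-h,1)$, flatness says that $\partial_j(g|_\Gamma)=0$. If we enlarge it to $(0,1+h)$, flatness says that $\partial_j(g|_\Gamma)=\lambda_j$, and we then call this derivative \emph{maximal}. So each of these three kinds of condition is a constraint, after rescaling $v$ if necessary.

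Write $x=(s,y,y')$ with $s=(s_0,\dots,s_4)$ and $y,y'\in\RR^d$. We call $y,y'$ the data coordinates. Let $\mathbf e_0,\dots,\mathbf e_4$ be the unit vectors in the $s$-space, and let $\Gamma_k$ be the face $\{s_l=0\text{ for all }l\ne k\}$. With $\one=(1,\dots,1)^T$, put
$$
M_0=I,\qquad M_3=\tfrac1d\one\one^T,\qquad M_4=\tfrac1d\one\xi^T .
$$
We impose the following conditions.
\begin{enumerate}
\item[(C1)] On $\{s=0\}$ all data derivatives vanish.
\item[(C2)] On $\Gamma_k$ the derivative along $(0,e_i,-M_ke_i)$ is constant, for all $k$ and $i$.
\item[(C3)] On $\{s=\mathbf e_3\}$ all data derivatives are maximal. On $\{s=\mathbf e_4\}$ the $y'$-derivatives are maximal.
\item[(C4)] For $l=1,2,4$, the $s_l$-derivative vanishes on the face where $s\in[\mathbf e_0,\mathbf e_0+\mathbf e_l]$ and $y'=0$. For $l=1,2$, the $s_0$-derivative vanishes on the face where $s\in[\mathbf e_l,\mathbf e_l+\mathbf e_0]$ and $y=0$.
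\item[(C5)] For each $k$, the $s_k$-derivative vanishes on $\Gamma_k\cap\{y=y'=0\}$ and is maximal on $\Gamma_k\cap\{y=y'=\one\}$.
\end{enumerate}

Let $g$ be a solution normalized by \eqref{eq:clamp}, and put $G_k(y,y')=g(\mathbf e_k,y,y')$. By (C1), $g=0$ on $\{s=0\}$. Hence the constants in (C2) vanish, and
$$
G_k(y,0)=G_k(0,M_ky)\qquad\text{for all small }y\ge0 .
$$
By (C5), $G_k(0,0)=0$ and $G_k(\one,\one)=\lambda_{s_k}$. Let $\lambda$ be the mean of the numbers $\lambda_{y'_i}$. The last identity for $k=3,4$, together with (C3), gives
$$
\lambda_{y_i}=\lambda\ \text{ for all }i,\qquad G_4(y,0)=\lambda\,\xi^Ty\ \text{ for small }y\ge0 .
$$
Since $g$ is nondecreasing in each variable, (C4) gives
$$
G_0(y,0)\ge G_l(y,0)\quad(l=1,2,4),\qquad G_l(0,y')\ge G_0(0,y')\quad(l=1,2).
$$
Put $\gamma(y)=G_0(y,0)=G_0(0,y)$. For small $y\ge0$ we obtain $\gamma(y)\ge\gamma(M_ly)$ for $l=1,2$, and $\gamma(y)\ge\lambda\xi^Ty$. So for each word $\bi$ and all sufficiently small $y\ge0$,
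$$
\lambda\,\xi^TM_\bi y\le\gamma(M_\bi y)\le\gamma(y)\le\lambda\,\one^Ty .
$$
If $\sM$ overflows, this forces $\lambda=0$. Then $g$ does not depend on the data coordinates, so $\lambda_{s_k}=G_k(\one,\one)=G_k(0,0)=0$. Thus $g$ is affine.

Now suppose that $\sM$ does not overflow. For $y\ge0$ define $\gamma(y)=\sup_\bi\xi^TM_\bi y$, and put
$$
G_k=\gamma(M_ky+y')\quad(k=0,1,2),\qquad G_k=\one^T(M_ky+y')\quad(k=3,4).
$$
These functions are convex, vanish at the origin, and have all partial derivatives in $[0,1]$. Take $\lambda_j=1$ for the data coordinates and $\lambda_{s_k}=G_k(\one,\one)$. On the cube define
$$
g=\max\Big\{0,\ \max_k\big(G_k-\lambda_{s_k}(1-s_k)\big)\Big\}.
$$
Then $0\le\partial_jg\le\lambda_j$, and the $k$-th term can be dropped where $s_k=0$. This gives (C1), (C2), (C3) and (C5). Condition (C4) follows from $\gamma(y)\ge\gamma(M_ly)$ for $l=1,2$, from $\gamma(y)\ge\xi^Ty$, and from $G_l(0,y')=G_0(0,y')$ for $l=1,2$. The extension \eqref{eq:clamp} is the required solution.
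\end{proof}

\section{Polygons with a neck}\label{sec:polygons}

In this section we consider polygons $\{|z|\le w(x)\}$. The function $w$ is concave and piecewise linear on an interval, and symmetric about its midpoint. It equals $1$ on a central subinterval, the \emph{neck}, and it equals $b>0$ at the two ends. The two remaining subintervals are the \emph{caps}.

We specify such a polygon by listing, from left to right, the outward normals of the upper edges of the right cap and the values of $w$ at their vertices. On an edge with normal $(\nu_1,\nu_2)$, $\nu_2>0$, we have $w'=-\nu_1/\nu_2$ and $d\sigma=\rho\,dx$ with $\rho=1/\nu_2$.

The \emph{marginal} $\bar\mu$ of a measure $\mu$ is its push-forward to the $x$-axis. For $\mu=d\sigma-dx\,dz$ it is $2(\rho-w)\,dx$, plus a mass $2b$ at each end. Let $\theta(z)$ equal $1/(2b)$ for $|z|\le b$ and $0$ otherwise.

\begin{lemma}\label{lem:vertical}
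Suppose $\rho\ge w/2$, and let $\mu=d\sigma-dx\,dz$. Then $\mu-\bar\mu\otimes\theta=\partial_z^2m'$, where $m'$ vanishes outside the polygon, is uniformly Lipschitz in $z$, and satisfies $m'\ge\frac b4(w-|z|)$.
\end{lemma}

\begin{proof}
Integrating twice in $z$ gives, on the polygon,
$$
m'=\rho(w-|z|)-\frac{(w-|z|)^2}{2}-(\rho-w)\frac{(b-|z|)_+^2}{2b}.
$$
This is nondecreasing in $\rho$, so it suffices to treat $\rho=w/2$. In that case
$$
m'\ge(w-|z|)\Big(\frac{|z|}2+\frac{(b-|z|)_+^2}{4b}\Big)\ge\frac b4(w-|z|).\qedhere
$$
\end{proof}

We need two families of polygons. The first will produce polynomial weights without changing the average scalar curvature. For $|t|<1$, let $D_t$ have neck $[-1-t,1+t]$, and
$$
\text{normals }(1,2),\ (2,3),\ (1,1),\qquad\text{widths }1,\ \tfrac59,\ \tfrac13,\ \tfrac19 .
$$
With the normals $(0,1)$ of the neck and $(1,0)$ of the end, consecutive normals form lattice bases. So $D_t$ is Delzant.

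\begin{lemma}\label{lem:D}
One has $|D_t|=|\partial D_t|=4(\frac{17}9+t)$, and $D_0$ is stable.
\end{lemma}

\begin{proof}
The three edges have horizontal lengths $\frac89,\frac13,\frac29$. So the upper half of a cap has area $\frac{56+12+4}{81}=\frac89$ and boundary measure $\frac49+\frac19+\frac29+\frac19=\frac89$. This gives the first claim.

Thus $\cL_{D_0}$ is the measure $d\sigma-dx\,dz$. Its marginal equals $\phi''$ for an even function $\phi$ supported on the interval. We have $\phi'=0$ on the neck and $\phi'=-2b$ at the right end. On the right cap, $\phi''=2(\rho-w)$ is first negative and then positive. Hence $\phi'<0$ on the right cap, and $\phi>0$ on the whole open interval.

Since $\rho\ge w/2$, Lemma \ref{lem:vertical} gives the certificate $\partial_x^2(\phi\theta)+\partial_z^2m'$. By Lemma \ref{lem:cert}, $\cL_{D_0}(f)=0$ forces $\partial_zf$ to be constant and $f(\cdot,0)$ to be affine. So $f$ is affine.
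\end{proof}

The second family consists of the Delzant polygons $Q$ with neck $[0,1]$ and
\begin{gather*}
\text{normals }(1,1),\ (3,2),\ (5,3),\ (7,4),\ (2,1),\\
\text{widths }1,\ 1-a,\ \tfrac23,\ \tfrac12,\ b+b_0,\ b.
\end{gather*}
Here $a,b$ are parameters and $b_0$ is a small rational number, fixed in the next lemma. We write $[-h,1+h]$ for the range of $x$. All these polygons satisfy $\rho\ge w/2$. Note also that $\rho=1$ on the neck and on the first edge.

A measure on $Q$ is \emph{balanced} if its marginal vanishes on the neck, and has zero mass and zero first moment on each cap. Put
$$
\pi_\delta(t)=\Big(1-\frac{81\,\delta^2t^2}{289}\Big)^4,\qquad
\varpi_\delta=\pi_\delta(x-\tfrac12)\,\pi_\delta(z),\qquad
A_\delta=\frac{\pi_\delta(1)}{\int_0^1\pi_\delta}.
$$

\begin{lemma}\label{lem:Q}
For a suitable rational $b_0>0$ there are a sequence of positive rationals $\delta\to0$ and polygons $Q_\delta\to Q_0$ in this family, such that $\varpi_\delta(d\sigma-A_\delta\,dx\,dz)$ is balanced on $Q_\delta$. The same holds for $\delta=0$.
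\end{lemma}

\begin{proof}
The marginal vanishes on the neck by the choice of $A_\delta$. By symmetry it is enough to consider the right cap. Let $2\Psi_1(a,b)$ and $2\Psi_2(a,b)$ be the integrals over it of $1$ and of $1+h-x$.

First take $\delta=b_0=0$, and solve $\phi''=\rho-w$ with $\phi(1)=\phi'(1)=0$. Then $\Psi_1=\phi'(1+h)+b$ and $\Psi_2=\phi(1+h)$. Consider an edge of horizontal length $L$ along which $w$ falls from $w_0$ to $w_1$. The increments of $\phi'$ and $\phi$ along it are
$$
L\Big(\rho-\frac{w_0+w_1}2\Big)\qquad\text{and}\qquad L\phi'_{\rm left}+\frac{L^2}2\Big(\rho-\frac{2w_0+w_1}3\Big).
$$
At the vertex of width $\frac12$, the values of $\phi'$ and $\phi$ are therefore
$$
U_1(a)=\frac{a^2}6+\frac a3-\frac{107}{1080},\qquad
U_0(a)=-\frac{a^3}{54}-\frac{31a^2}{540}+\frac{29a}{270}-\frac{1073}{58320}.
$$
Consequently
$$
\Psi_1=U_1+\frac{6b+2b^2}7,\qquad
\Psi_2=U_0+\frac27(1-2b)U_1-\frac{(1-2b)^2(1+4b)}{294}.
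$$

We work on the rectangle $0.24\le a\le0.26$, $0\le b\le0.02$. The function $U_1$ is increasing, and
\begin{gather*}
-0.0095<U_1(0.24)<-0.0094,\qquad -0.0012<U_1(0.26)<-0.0011,\\
U_0(0.24)<0.0039,\qquad U_0(0.26)>0.0053,\\
0.27<\tfrac27(1-2b)<0.29,\qquad 0.0033<\tfrac1{294}(1-2b)^2(1+4b)<0.0035 .
\end{gather*}
Hence
$$
\Psi_1(a,0)<0<\Psi_1(a,0.02),\qquad \Psi_2(0.24,b)<0<\Psi_2(0.26,b).
$$
Fix a small rational $b_0>0$ for which these strict inequalities persist for all small $\delta\ge0$. By the Poincar\'e--Miranda theorem, $\Psi_1$ and $\Psi_2$ have a common zero in the rectangle. Let $\delta\to0$ along a sequence for which these zeros converge. The limit is a common zero for $\delta=0$, so it has $b>0$.
\end{proof}

Let $\cW$ be the space of polynomials in $(x,z)$ that have degree at most $8$ in each variable and are even in $z$. We fix norms on all finite dimensional spaces that occur. Let $\varrho_1(x)$ be the distance to the neck and $\varrho_2(x)$ the distance to the ends. Define
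$$
m_0=\varrho_1^3\varrho_2\,\theta(z),\qquad m_0'=w-|z|
$$
on $Q$, and extend both by zero. Consider the measures
\begin{equation}\label{eq:mu2}
\mu=p\,d\sigma+\beta(x)\theta(z)\,dx\,dz ,
\end{equation}
where $p\in\cW$, and $\beta$ is Lipschitz and is a polynomial of degree at most $8$ on the neck. Put $\|\mu\|=\|p\|+\|\beta\|_{C^{0,1}}$. We identify a density on $Q$ with the measure it defines.

\begin{lemma}\label{lem:E}
For $(Q,\delta)$ near $(Q_0,0)$ the following hold, with uniform constants $c,C>0$.
\begin{enumerate}
\item For each $\mu$ as in \eqref{eq:mu2} there is a unique polynomial
$$
E\mu=r_1(x)\pi_\delta(z)+r_2(x)(z^2-\tfrac13)\in\cW,\qquad \deg r_1\le8,\quad \deg r_2\le3,
$$
such that $\mu-E\mu$ is balanced.
\item $\mu-E\mu=\partial_x^2m+\partial_z^2m'$, where
$$
|m|\le C\|\mu\|m_0,\qquad |m'|\le C\|\mu\|m_0',\qquad |\partial_xm|+|\partial_zm'|\le C\|\mu\|.
$$
\item For $\mu=d\sigma$ one can also arrange $m\ge cm_0$ and $m'\ge cm_0'$.
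\end{enumerate}
\end{lemma}

\begin{proof}
(1) The marginal on the neck determines $r_1$. The second term has marginal $\frac23w(w^2-1)r_2$. This vanishes on the neck. If it is balanced, then $r_2$ has two zeros in each cap, so $r_2=0$. Hence the four conditions on the caps determine $r_2$ uniquely.

Note that $E$ is linear, depends continuously on $(Q,\delta)$, and preserves rationality when $Q$ and $\delta$ are rational.

(2) We may assume $\|\mu\|=1$. The marginal density of $\mu-E\mu$ is Lipschitz near $x=0,1$ and vanishes on the neck, so it is $O(\varrho_1)$. On the right cap put
$$
m_1=h^{-3}\varrho_1^3\varrho_2\,p(1+h,z)\,\one_{\{|z|\le b\}} .
$$
Define $m_1$ in the same way on the left cap, using $p(-h,z)$, and put $m_1=0$ on the neck. Then $\partial_x^2m_1$ is balanced. It equals $p\,d\sigma$ on the two end edges, plus a density that is $O(\varrho_1)$.

So $\nu=\mu-E\mu-\partial_x^2m_1$ is balanced and has no mass on the end edges. Therefore $\bar\nu=\phi''$ with $\phi$ supported on the caps, $\phi=O(\varrho_1^3)$ and $\phi=O(\varrho_2^2)$. Take $m=m_1+\phi\theta$.

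The remainder $\nu-\bar\nu\otimes\theta$ is even in $z$ and has zero marginal. On each vertical line it is thus a bounded measure on $[-w,w]$ with zero mass and zero first moment. Its double primitive $m'$ is uniformly Lipschitz in $z$ and vanishes for $|z|\ge w$.

(3) Below, $o(1)$ refers to $(Q,\delta)\to(Q_0,0)$. By Lemma \ref{lem:Q} and uniqueness, $E(d\sigma)=1+o(1)$. Put $\nu=d\sigma-E(d\sigma)$, write $\bar\nu=\phi''$ with $\phi$ supported on the caps, and take $m=\phi\theta$. The measure $\nu-\bar\nu\otimes\theta$ differs from the one in Lemma \ref{lem:vertical} by an even density of size $o(1)$ with zero marginal. So $m'\ge(\frac b4-o(1))m_0'$.

For $(Q_0,0)$ we have $\phi''=2(\rho-w)$. Along the right cap this is positive, then negative, then positive. Also $\phi'=0$ at the neck and $\phi'=-2b$ at the end. Hence $\phi'$ changes sign exactly once, and $\phi>0$ on the open cap. For nearby $(Q,\delta)$, the function $\phi$ is uniformly close to this one. Moreover $\phi''=(2+o(1))\varrho_1$ along the first edge, and $\phi=2b\varrho_2+O(\varrho_2^2)$ at the end. Thus $\phi\ge c\varrho_1^3\varrho_2$.
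\end{proof}

\section{Polynomial densities}\label{sec:densities}

Let $P=Q^N$, with coordinates $\zeta=(x_j,z_j)_{j\le N}$. Put $\cV=\cW^{\otimes N}$ and $\varpi=\varpi_\delta^{\otimes N}\in\cV$. Define $T\colon\cV\to\cV$ by applying $p\mapsto-E(p\,d\sigma)$ in one factor at a time and summing over the $N$ factors. By Lemma \ref{lem:Q} and the uniqueness in Lemma \ref{lem:E},
\begin{equation}\label{eq:Tvarpi}
T\varpi=-NA_\delta\,\varpi\qquad\text{when }Q=Q_\delta .
\end{equation}

For a box $B=\prod_j(a_j,a_j')$ appearing in a constraint, put
$$
\beta_B(\zeta)=\prod_j\big((x_j-a_j)(a_j'-x_j)\big)_+^4\,\theta(z_j).
$$
For an instance $\sM$ put $\nu_\sM=\sum\partial_v^2\beta_B$. The sum runs over the constraints $(B,v)$ of Proposition \ref{prop:compiler}, and $v$ acts in the $x$-variables. This is a linear combination, with bounded coefficients, of finitely many tensor products of densities $\beta(x)\theta(z)$ as in \eqref{eq:mu2}. We can therefore define
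$$
r_\sM=E^{\otimes N}\nu_\sM\in\cV .
$$
It is bounded independently of $\sM$. For fixed rational $Q$ and $\delta$, it is rational and computable from $\sM$.

\begin{proposition}\label{prop:mu}
There are $\eps_1,C_0>0$ such that the following holds for all $(Q,\delta)$ near $(Q_0,0)$ and all instances $\sM$. Let $p\in\cV$ with $\|p-1\|\le\eps_1$, let $0<\eps\le\eps_1$, and put
$$
\mu=p\,d\sigma+(Tp+\eps r_\sM)\,d\zeta .
$$
\begin{enumerate}
\item The measure $\mu$ has a certificate in which the number of terms, $|v|$, $m_v$ and $|\partial_vm_v|$ are all bounded by $C_0$.
\item If $\sM$ overflows, then $\mu(g)>0$ for every non-affine $g\in\cC(P)$.
\item Otherwise $\mu(g)=0$ for some non-affine Lipschitz convex function $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
The boundary measure of $P$ is the sum over $j$ of $d\sigma$ in the $j$-th factor times Lebesgue measure in the others. Expand $p-1$ in monomials. In each factor, apply Lemma \ref{lem:E}(3) to the term $1$ and Lemma \ref{lem:E}(2) to these monomials.

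For $r_\sM-\nu_\sM$, use the identity
$$
\bigotimes_jE\mu_j-\bigotimes_j\mu_j=\sum_j\Big(\bigotimes_{i<j}E\mu_i\Big)\otimes(E\mu_j-\mu_j)\otimes\Big(\bigotimes_{i>j}\mu_i\Big)
$$
and Lemma \ref{lem:E}(2). For small $\eps_1$ we obtain
\begin{equation}\label{eq:certP}
\mu=\sum_j\big(\partial_{x_j}^2m_j+\partial_{z_j}^2m_j'\big)+\eps\sum_{(B,v)}\partial_v^2\beta_B ,
\end{equation}
where, on $P$, the functions $m_j$ and $m_j'$ lie between two fixed positive multiples of $m_0(x_j,z_j)$ and $m_0'(x_j,z_j)$ respectively. The derivative bounds also come from Lemma \ref{lem:E}. This proves (1).

Suppose $\mu(g)=0$. By Lemma \ref{lem:cert} every $\partial_{z_j}g$ is constant. After subtracting a linear function, $g$ depends only on $x$. The same lemma then shows that $g$ is a solution of the constraints. So (2) follows from Proposition \ref{prop:compiler}.

For (3), take the Lipschitz solution $g(x)$ from Proposition \ref{prop:compiler}. Each term $\partial_v^2m_v$ of \eqref{eq:certP} contributes $-\int\partial_vm_v\,\partial_vg$ to $\mu(g)$. On almost every line parallel to $v$, the function $m_v$ is Lipschitz and $\partial_vg$ is constant on each component of $\{m_v>0\}$. So every contribution vanishes.
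\end{proof}

\section{Construction of the polarizations}\label{sec:construction}

We now build a family of centrally symmetric polytopes $R(\zeta)$, $\zeta\in P$, whose volumes and boundary volumes reproduce the measure in Proposition \ref{prop:mu}.

Let $t_1,\dots,t_{2N}$ be the functions $x_j-\frac12$ and $z_j$, and put
$$
D(\zeta)=\prod_{i=1}^{2N}\big(D_{\delta t_i}\times D_{-\delta t_i}\big)^4 .
$$
This is a product of $16N$ polygons. By Lemma \ref{lem:D}, $|D(\zeta)|=\mathsf v\,\varpi(\zeta)$ with $\mathsf v=(68/9)^{16N}$.

Let $\cA$ be the set of ways to choose one edge in each of the $16N$ polygons. For $\alpha\in\cA$, let $\mathsf v\,v_\alpha(\zeta)$ be the product of the lattice lengths of the chosen edges. Since area equals perimeter in each factor,
\begin{equation}\label{eq:sumv}
\sum_{\alpha\in\cA}v_\alpha=\varpi .
\end{equation}
Two edges of $D_t$ have length $2(1+t)$, and the others have constant length. So for $\delta>0$ the $v_\alpha$ span all polynomials of degree at most $8$ in each $t_i$.

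The set $\cA$ carries the involution $\alpha\mapsto-\alpha$ that takes opposite edges. For each $j$ it also carries the involution that exchanges the four factors $D_{\delta z_j}$ with the four factors $D_{-\delta z_j}$. A vector $\ell\in\RR^\cA$ is called \emph{symmetric} if it is invariant under all these involutions. By averaging,
\begin{equation}\label{eq:onto}
\ell\longmapsto\sum_\alpha\ell_\alpha v_\alpha\quad\text{maps the symmetric vectors onto }\cV .
\end{equation}

\subsection*{An auxiliary polygon}
One more factor will keep our cuts disjoint and provide parameters that enter linearly. Start from a square and repeatedly cut off all corners by a small rational amount. By Lemma \ref{lem:cuts} we reach a stable, centrally symmetric, rational Delzant polygon with at least $|\cA|+16$ vertices. Attach distinct vertices to the elements of $\cA$, with opposite vertices for $\alpha$ and $-\alpha$. Choose also eight further pairs of opposite vertices.

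Cutting a corner by $\ell$ creates an edge of lattice length $\ell$. It lowers the perimeter by $\ell$ and the area by $\ell^2/2$. Let $S^*$ be obtained by cutting all chosen corners by a rational $\ell^*>0$, so small that $S^*$ is stable. Then
$$
R^*=D_0^{16N}\times S^*
$$
is stable. We apply Lemma \ref{lem:cuts} to $R^*$, allowing all sums of distinct normals of $R^*$ that meet along a face. Fix a rational $\eps_2>0$ so small that changing the sizes of the cuts by at most $\eps_2$ preserves the fan and keeps the product in the interior of the neighborhood given by that lemma.

Given a rational symmetric vector $\ell$, let $S$ be obtained by cutting the corner $\alpha$ by $\ell_\alpha$, and the eight further pairs by $\bar\ell\pm\sigma_1,\dots,\bar\ell\pm\sigma_4$. We require $|\partial S|$ and $|S|$ to keep the values they have when
$$
\ell_\alpha=\bar\ell=\ell^*,\qquad \sum_i\sigma_i^2=\eps_2^2/4 .
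$$
For $\ell$ in a small neighborhood $\mathcal U$ of the constant vector $\ell^*$, this determines a rational $\bar\ell$ near $\ell^*$ and a rational value of $\sum\sigma_i^2$ near $\eps_2^2/4$. By Lagrange's four square theorem, rational $\sigma_i$ exist and can be found by search. All sizes then lie within $\eps_2$ of $\ell^*$. Thus the lengths $\ell_\alpha$ vary freely while $|S|$ and $|\partial S|$ stay fixed.

\subsection*{The cuts}
Each $\alpha\in\cA$ determines a face of $D(\zeta)\times S$, namely the product of the chosen edges and the edge of $S$ of length $\ell_\alpha$. It has codimension $k=16N+1$. These faces are pairwise disjoint, because the corresponding edges of $S$ are.

For small $\eta>0$, let $R(\zeta)$ be obtained from $D(\zeta)\times S$ by imposing, for each $\alpha$, the inequality
$$
l_{F_1}+\dots+l_{F_k}\ge\eta ,
$$
where $F_1,\dots,F_k$ are the facets containing the face. This is a toric blow-up. So $R(\zeta)$ is a centrally symmetric Delzant polytope, and its fan is independent of $\zeta$ and $\ell$. Put
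$$
p(\zeta)=\frac{|R(\zeta)|}{\mathsf v|S|},\qquad q(\zeta)=\frac{|\partial R(\zeta)|}{\mathsf v|S|}.
$$

We compute the effect of one cut. In a Delzant polygon, the segment at small lattice distance $l$ from an edge of length $L$ has length $L+n'l$ for some integer $n'$. The removed volume is thus the integral of $\prod_{i=1}^k(L_i+n'_il_i)$ over the simplex $\{l_i\ge0,\ \sum l_i\le\eta\}$.

The boundary gains the integral of the same product over the slanted facet of this simplex, and loses its integrals over the $k$ coordinate facets. For each $i$ it also loses twice the integral over the simplex of the product with the $i$-th factor omitted. Each facet of the simplex has lattice volume $\eta^{k-1}/(k-1)!$. All these quantities are affine in each $L_i$ separately.

It follows that $p,q\in\cV$ for symmetric $\ell$, that they are affine functions of $\ell$, and that
\begin{equation}\label{eq:pq}
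p=\varpi+O(\eta^k),\qquad q=A'\varpi-c_0\eta^{k-1}\sum_\alpha\ell_\alpha v_\alpha+O(\eta^k).
\end{equation}
Here $A'=16N+|\partial S|/|S|$ and $c_0^{-1}=(k-2)!\,|S|$.

\begin{proposition}\label{prop:solve}
Let $\delta$ be a sufficiently small member of the sequence in Lemma \ref{lem:Q}. Let $\eta>0$ be rational and sufficiently small, depending on $\delta$. Then there are a rational polygon $Q$ near $Q_\delta$ and rational numbers $A$ and $\eps>0$ with the following property. From any instance $\sM$ one can compute a rational symmetric $\ell\in\mathcal U$ such that
\begin{equation}\label{eq:exact}
\delta q-Ap=Tp+\eps r_\sM ,
\end{equation}
and the hypotheses of Proposition \ref{prop:mu} hold.
\end{proposition}

\begin{proof}
Take $A=NA_\delta+\delta A'-\delta c_0\eta^{k-1}\ell^*$. By \eqref{eq:sumv} and \eqref{eq:pq}, equation \eqref{eq:exact} becomes
$$
\delta c_0\sum_\alpha(\ell^*-\ell_\alpha)v_\alpha+O(\eta)=\eta^{1-k}\big((T+NA_\delta)\varpi+\eps r_\sM\big).
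$$
The term $O(\eta)$ is an affine function of $\ell$, and it is uniform for $Q$ near $Q_\delta$.

By \eqref{eq:onto} there is a rational subspace of symmetric vectors that maps isomorphically onto $\cV$. We look for $\ell-\ell^*$ in this subspace. For small $\eta$ this is an invertible linear system, and its solution lies in $\mathcal U$ whenever the right side is small enough.

Fix $\eta$. By \eqref{eq:Tvarpi} and continuity, the right side is as small as we like if $Q$ is a rational polygon close enough to $Q_\delta$ and $\eps$ is small enough. These choices are independent of $\sM$, since $r_\sM$ is bounded. All coefficients are rational, so $\ell$ is rational and computable. Finally $\|p-1\|\le\eps_1$ for small $\delta$ and $\eta$, by \eqref{eq:pq}.
\end{proof}

With these choices, define
$$
\Pi_\sM=\{(\zeta,\delta^{-1}u)\mid \zeta\in P,\ u\in R(\zeta)\}.
$$
The defining functions of $\delta^{-1}R(\zeta)$ have integral slopes in $\zeta$. At each vertex of $\Pi_\sM$, the normals form a block triangular matrix whose diagonal blocks come from $P$ and from $R(\zeta)$. Hence $\Pi_\sM$ is a rational Delzant polytope. Its fan does not depend on $\sM$, and its dimension is
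$$
2N+32N+2=68d+172 .
$$
Let $X$ be the toric variety of this fan. Let $L_\sM$ be the ample line bundle given by the least integral dilate of $\Pi_\sM$.

\section{The main estimate}\label{sec:estimate}

We use $(\zeta,u)$ as coordinates on $\Pi_\sM$. Let $\mu=p\,d\sigma+(\delta q-Ap)\,d\zeta$. By \eqref{eq:exact}, this is the measure of Proposition \ref{prop:mu}. Let $\bar f(\zeta)$ be the average of $f$ over $R(\zeta)$, and put
\begin{align}
\cL(f)&=\int_{\partial P}\int_{R(\zeta)}f\,du\,d\sigma+\int_P\Big(\delta\int_{\partial R(\zeta)}f\,d\sigma-A\int_{R(\zeta)}f\,du\Big)d\zeta\notag\\
&=\mathsf v|S|\,\mu(\bar f)+\delta\int_P\cL_{R(\zeta)}\big(f(\zeta,\cdot)\big)\,d\zeta.\label{eq:split}
\end{align}
Since $\mu$ has a certificate, $\mu(1)=0$ and so $\cL(1)=0$. Therefore $\cL$ is a positive multiple of $\cL_{\Pi_\sM}$.

The average $\bar f$ of a convex function need not be convex. To control the first term in \eqref{eq:split}, we sweep out $\Pi_\sM$ by affine sections that almost preserve the normalized volume. Write $D_t=\bigcap_F\{l_F+ta_F\ge0\}$, where the $l_F$ define $D_0$.

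\begin{lemma}\label{lem:V}
For each small $\kappa>0$ there is a smooth vector field $V$ on $D_0$ such that:
\begin{enumerate}
\item $dl_F(V)=-a_F$ wherever $l_F\le\kappa/2$;
\item $\dv V$ is constant on the set where all $l_F\ge\kappa$;
\item $|\dv V|\le C$, with $C$ independent of $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0=\chi(x)\partial_x$, where $\chi$ is smooth and odd and equals $1$ for $x\ge\frac12$. Then $dl_F(Y_0)=-a_F$ near each edge $F$.

Choose $\lambda$ so that $Y_0-\lambda(x\partial_x+z\partial_z)$ has zero total flux through $\partial D_0$. The flux density is constant on each edge. Its primitive along the boundary is therefore continuous and affine on each edge, and it extends to a smooth function $H$. With the appropriate sign, the field
$$
Y_1=\lambda(x\partial_x+z\partial_z)\pm(H_z\partial_x-H_x\partial_z)
$$
has constant divergence and satisfies $dl_F(Y_1-Y_0)=0$ on each $F$.

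Let $\psi$ be smooth, with $\psi=0$ on $[0,\frac12]$ and $\psi=1$ on $[1,\infty)$. Put
$$
V=Y_0+\Big(\prod_F\psi(l_F/\kappa)\Big)(Y_1-Y_0).
$$
Then (1) and (2) hold, and (3) follows from $|dl_F(Y_1-Y_0)|\le Cl_F$.
\end{proof}

\begin{proposition}\label{prop:lift}
If $\delta$ is small enough, and then $\eta$ is small enough, there is $c'>0$ such that the following holds for all instances. Every $f\in\cC(\Pi_\sM)$ that is even in $u$ satisfies
$$
\cL(f)\ge c'\int_P\int_{R(\zeta)}\big(f(\zeta,u)-f(\zeta,0)\big)\,du\,d\zeta .
$$
\end{proposition}

\begin{proof}
By dilation and Fatou's lemma we may assume that $f$ is continuous. Put $\tilde f=f-f(\zeta,0)\ge0$. Below, $c$ and $C$ are independent of $\kappa,\delta,\eta$ and $\sM$, while $C_\kappa$ may depend on $\kappa$.

For $|t|$ small in terms of $\kappa$, the map $\mathrm{id}+tV$ is an embedding. It pulls $l_F+ta_F$ back to $l_F$ where $l_F\le\kappa/2$, and to a function exceeding $\kappa/4$ elsewhere. So it is a diffeomorphism from $D_0$ onto $D_t$.

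Let $\Phi_\zeta$ be the product of the maps $\mathrm{id}\pm\delta t_iV$ on the $16N$ polygons and the identity on $S$. Let $R_\circ$ be the polytope $R(\zeta)$ at the point where all $t_i=0$. If $\eta<\kappa/4$, then $\Phi_\zeta$ preserves the cuts, and so maps $R_\circ$ diffeomorphically onto $R(\zeta)$. For fixed $u\in R_\circ$, the point $\Phi_\zeta(u)$ is affine in $\zeta$. Hence
$$
f_u(\zeta)=f(\zeta,\Phi_\zeta(u))
$$
is convex on $P$.

Put $j_u(\zeta)=\det D\Phi_\zeta(u)/|R(\zeta)|$. Then
$$
\int_{R_\circ}j_u\,du=1,\qquad \int_{R_\circ}j_uf_u\,du=\bar f .
$$
Let $\Omega\subset R_\circ$ be the set where $l_F<\kappa$ for some edge $F$ of one of the $16N$ polygons. Its volume is at most $C\kappa$. The term of first order in $\delta$ in $\det D\Phi_\zeta$ is a sum of terms $\pm\delta t_i\dv V$. These cancel in pairs outside $\Omega$, and they are bounded by $C\delta$ on $\Omega$. Thus
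$$
\|\det D\Phi_\zeta(u)-1\|_{C^2(P)}\le C\delta\,\one_\Omega(u)+C_\kappa\delta^2 .
$$
Integrating over $u$ gives the corresponding bound for $|R(\zeta)|$, and so
\begin{equation}\label{eq:ju}
|\nabla_\zeta j_u|+|\nabla^2_\zeta j_u|\le C\delta\big(\one_\Omega(u)+\kappa\big)+C_\kappa\delta^2 .
\end{equation}

Let $\mu=\sum_v\partial_v^2m_v$ be the certificate from Proposition \ref{prop:mu}. Then
$$
\sum_v\partial_v^2(j_um_v)=j_u\,\mu+\cE_u\,d\zeta,\qquad
\cE_u=\sum_v\big(2\,\partial_vj_u\,\partial_vm_v+m_v\,\partial_v^2j_u\big).
$$
The function $\cE_u$ satisfies a bound of the form \eqref{eq:ju}, and $\int_{R_\circ}\cE_u\,du=0$. The left side above is a certificate, so it is nonnegative on $f_u$ by Lemma \ref{lem:cert}. Integrating over $u$ gives
$$
\mu(\bar f)\ge-\int_P\int_{R_\circ}\cE_u\,\big(f_u(\zeta)-f(\zeta,0)\big)\,du\,d\zeta .
$$

For small $\delta$ and $\eta$, Lemma \ref{lem:cuts} applies to every $R(\zeta)$. Moreover $\Phi_\zeta(\Omega)$ lies in $R(\zeta)\setminus(1-C\kappa)R(\zeta)$. We change variables by $\Phi_\zeta$, and apply \eqref{eq:shell} to this shell and to all of $R(\zeta)$. This yields
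$$
\mu(\bar f)\ge-\delta\,(C\kappa+C_\kappa\delta)\int_P\int_{\partial R(\zeta)}\tilde f\,d\sigma\,d\zeta .
$$
Together with \eqref{eq:split} and \eqref{eq:slack}, we get
$$
\cL(f)\ge\delta\,(c-C\kappa-C_\kappa\delta)\int_P\int_{\partial R(\zeta)}\tilde f\,d\sigma\,d\zeta .
$$
Choose $\kappa$ with $C\kappa<c/3$, then $\delta$ with $C_\kappa\delta<c/3$, and then $\eta$. The claim follows from \eqref{eq:shell} with $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Fix $\delta$ and $\eta$ so that Propositions \ref{prop:solve} and \ref{prop:lift} both apply, and fix $Q,A,\eps$ accordingly. All choices made so far amount to finitely many rational constants that are independent of $\sM$, and we build them into the algorithm. So $\sM\mapsto L_\sM$ is computable.

The functional $\cL$ is invariant under $u\mapsto-u$. So $\cL(f)=\cL(f^+)$, where $f^+$ is the part of $f$ that is even in $u$. Proposition \ref{prop:lift} now gives (1).

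Suppose $\sM$ overflows, and let $f\in\cC(\Pi_\sM)$ satisfy $\cL(f)=0$. By Proposition \ref{prop:lift}, $f^+=g(\zeta)$ for some $g\in\cC(P)$. By \eqref{eq:split}, $\mu(g)=0$, so $g$ is affine by Proposition \ref{prop:mu}(2). Hence $f$ is affine. Thus $\Pi_\sM$ is stable, and $c_1(L_\sM)$ contains a cscK metric by Theorem \ref{thm:toric}.

Suppose $\sM$ does not overflow. The function $g(\zeta)$ of Proposition \ref{prop:mu}(3) is convex and non-affine on $\Pi_\sM$, and $\cL(g)=0$ by \eqref{eq:split}. By Theorem \ref{thm:toric} there is no cscK metric in $c_1(L_\sM)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $d=47$ in Theorem \ref{thm:reduction}, so that $\dim X=3368$. An algorithm deciding the existence of cscK metrics on $X$ would decide overflow. This contradicts Theorem \ref{thm:BC}.
\end{proof}

\section{Consequences for stability and the Ricci iteration}\label{sec:consequences}

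\begin{proof}[Proof of Corollary \ref{cor:ite}]
Torus equivariant test configurations correspond to rational piecewise linear convex functions, and their Futaki invariants are computed by the Donaldson functional \cite{Don}. So Theorem \ref{thm:reduction}(1) says that $(X,L_\sM)$ is equivariantly K-semistable.

By Tian--Zhang \cite[\S5 and Corollary 2.3]{TZ}, equivariant K-semistability for a reductive group implies K-semistability, and the latter is equivalent to geodesic semistability. By \cite[Theorem 1.3]{CC2}, geodesic semistability implies that for every K\"ahler form $\omega_i$ in the class and every $\tau>0$, the equation
$$
\tr_{\omega_{i+1}}\Ric(\omega_{i+1})-\bar R=\tau^{-1}\big(\tr_{\omega_{i+1}}\omega_i-n\big)
$$
has a solution $\omega_{i+1}$ in the class. A closed $(1,1)$-form is harmonic exactly when its trace is constant, so this equation is equivalent to \eqref{eq:ite}. Thus the iteration exists.

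By \cite[Theorem 1.6]{Zh}, it converges to a cscK metric modulo automorphisms if and only if the class contains one. This is undecidable by Theorems \ref{thm:reduction} and \ref{thm:BC}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:margin}]
Suppose that $\mathfrak m(L)\ge\varphi(L)$ whenever $c_1(L)$ contains a cscK metric. Given $\sM$, let $\Pi$ be the polytope of $L_\sM$, with barycenter $o$. We run two searches in parallel. The first looks for a word showing that $\sM$ overflows. The second looks for a rational piecewise linear convex function $f\ge f(o)=0$ with
$$
\cL_\Pi(f)<\varphi(L_\sM)\int_{\partial\Pi}f\,d\sigma .
$$

If $\sM$ overflows, the first search terminates, and by our assumption the second does not. Otherwise $\cL_\Pi$ vanishes on a non-affine continuous convex function. After subtracting a supporting affine function at $o$, we can approximate it uniformly by functions of the kind being searched. So the second search terminates, and the first does not.

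This decides overflow, which is impossible. Hence $\mathfrak m(L)<\varphi(L)$ for some $L$ whose class contains a cscK metric, and $\mathfrak m(L)>0$ by Theorem \ref{thm:toric}.
\end{proof}

\end{document}
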